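\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Conf}{\operatorname{Conf}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{ConditionA}{Condition A}
\newtheorem*{ConditionB}{Condition B}

\title{The mod $\ell$ homology of all Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

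\begin{document}

\begin{abstract}
We determine the homology of every finitely generated Coxeter group with coefficients in $\F_\ell$, for every prime $\ell$ and in all degrees. It is a direct sum over the conjugacy classes of finite parabolic subgroups whose components carry labels from an explicit universal list. Each summand is computed by a finite complex attached to the normalizer. At the prime $2$, both the labels and the complexes are given by combinatorial rules on the Coxeter diagram. It follows that the mod $2$ equivariant spectral sequence of the barycentrically subdivided Davis complex degenerates, and that Quillen's map is surjective in mod $2$ cohomology for every Coxeter group.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $(W,S)$ is a Coxeter system with $S$ finite, and $\ell$ is a prime number. The group $W$ has finite virtual cohomological dimension, and its integral homology is finite in positive degrees. One would like to read this homology off from the Coxeter diagram. By reducing torsion sub-complexes, Rahm \cite[Section 3]{Rahm} did so at odd primes for the triangle and tetrahedral groups. For the Bianchi groups, he obtained formulae above the virtual cohomological dimension which involve only conjugacy classes of finite subgroups. Here we give a formula in terms of finite subgroups and their normalizers for all Coxeter groups, at all primes and in all degrees.

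For general $W$, formulae were previously available up to degree $3$. Howlett \cite{Howlett88} computed $\Ho_2$, and Boyd \cite{Boyd} treated $\Ho_3$, noting that the differentials of her spectral sequence become harder to handle as the degree grows. Akita \cite{Akita} proved a vanishing range at odd primes. De Concini and Salvetti \cite{DCS} constructed a free resolution, with which one can compute for one group and one degree at a time. Answers in all degrees were known for special classes, among them the symmetric groups \cite{Nakaoka}, other finite Coxeter groups \cite{Swenson,Guerra,Lannes}, the right-angled groups \cite{Rusin}, and the groups without finite parabolic subgroups of rank three \cite{PrideStohr}.

\subsection*{Results at all primes}
A subset $T\subset S$ is \emph{spherical} if it generates a finite group $W_T$. We identify $T$ with its Coxeter diagram. The \emph{finite parabolic subgroups} are the conjugates of these $W_T$. Let $U$ be the interior of the Tits cone, an open convex set on which $W$ acts properly.

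For each prime $\ell$ and each connected spherical diagram $T$, we construct a graded set $L(T)$ of \emph{labels}, with an action of the group $\Aut(T)$ of diagram automorphisms. These sets do not depend on $W$, and they are listed in Proposition~\ref{list}. For instance, at $\ell=2$ the diagram $\mathbf A_1$ has one label in each positive degree, and $\mathbf A_2$ has none.

A \emph{labelled parabolic} is a pair $\pi=(P,x)$, where $P$ is a finite parabolic subgroup and $x$ assigns a label to each component of its diagram. We allow $P=1$. The sum of the degrees of the labels is denoted by $|x|$. We attach the following objects to $\pi$.
\begin{itemize}
\item $N_\pi$ is the stabilizer of $\pi$ under conjugation. The group $G_\pi=N_\pi/P$ acts on the fixed point set $U^P$.
\item $O_\pi$ is the set of components with a label of odd degree if $\ell$ is odd, and is empty if $\ell=2$. The character $\sgn\colon G_\pi\to\F_\ell^\times$ is the sign of the permutation of $O_\pi$.
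\item $R_\pi\subset G_\pi$ is generated by the elements which act as a reflection on $U^P$ and trivially on $O_\pi$. We choose a closed chamber $C_\pi\subset U^P$ for $R_\pi$. Its stabilizer $Y_\pi$ satisfies $G_\pi=R_\pi\rtimes Y_\pi$.
\item $Z_\pi\subset C_\pi\times\R^{O_\pi}$ is the set of points whose stabilizer in $Y_\pi$ has order prime to $\ell$.
\end{itemize}

\begin{theorem}\label{main}
For every Coxeter system $(W,S)$, every prime $\ell$ and every $q\geq0$,
$$\Ho_q(W;\F_\ell)\;\cong\;\bigoplus_{\pi=(P,x)}\Ho^{Y_\pi}_{q-|x|}(Z_\pi;\sgn),$$
where $\pi$ runs through the conjugacy classes of labelled parabolics. Each of these equivariant homologies is computed by a finite chain complex, and only finitely many different complexes occur. If $\ell=2$, or if $S$ has no subdiagram $\mathbf A_{\ell^2-1}$, then the summand of $\pi$ is the group homology $\Ho_{q-|x|}(Y_\pi;\sgn)$.
\end{theorem}

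By the universal coefficient theorem, this gives the number of cyclic summands in the $\ell$--primary part of every $\Ho_q(W;\Z)$. We do not determine their orders.

\subsection*{Results at the prime $2$}
For $T$ spherical with longest element $w_T$, let $\iota_T$ be the opposition involution $s\mapsto w_Tsw_T$. A \emph{labelled subset} $(J,x)$ is a spherical subset with a label on each component. If $s\notin J$ and $J\cup\{s\}$ is spherical, the \emph{move} at $s$ replaces $(J,x)$ by its image under $\iota_{J\cup\{s\}}$. For $T$ spherical, a \emph{$T$--class} is an equivalence class of labelled subsets of $T$ under the moves inside $T$. It is \emph{rigid} if none of its members is fixed by such a move.

\begin{theorem}\label{two}
Let $\ell=2$. Then each $Y_\pi$ has a finite classifying space. Moreover, $\Ho_*(W;\F_2)$ is the homology of the following chain complex. Its basis consists of the pairs $(T,c)$ with $T$ spherical and $c$ a rigid $T$--class. The degree of $(T,c)$ is $|x|+|T\setminus J|$ for $(J,x)\in c$, and
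$$\partial(T,c)=\sum_{s\in T}\ \sum_{c'\subset c}(T\setminus\{s\},c'),$$
where $c'$ runs through the $(T\setminus\{s\})$--classes contained in $c$.
\end{theorem}

\begin{corollary}\label{ring}
For every Coxeter group, the mod $2$ equivariant spectral sequence of the barycentrically subdivided Davis complex degenerates at $E^2$. Quillen's map
$$\Ho^*(W;\F_2)\to\lim\nolimits_E\Ho^*(E;\F_2),$$
where $E$ runs through the category of elementary Abelian $2$--subgroups, is surjective. Its kernel is the nilradical, which has dimension $\sum_{\pi:\,|x|<q}\dim\Ho_{q-|x|}(Y_\pi;\F_2)$ in degree $q$.
\end{corollary}

The splitting of a normalizer into a reflection part and a complement, the moves, and classifying complexes for such complements come from the work of Howlett \cite{Howlett80}, Deodhar \cite{Deodhar}, Brink \cite{Brink}, Brink--Howlett \cite{BrinkHowlett}, Borcherds \cite{Borcherds} and Allcock \cite{Allcock}. Our labels play the r\^ole of the cuspidal data in Harish-Chandra theory. At odd primes we rely on the known homology of the symmetric groups and of the braid groups. At the prime $2$, the homology of the finite Coxeter groups, including $W(\mathbf E_8)$, comes out of the same induction as the general result.

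\subsection*{Organization of the paper}
In Section~\ref{reduction}, we construct a comparison map and reduce its bijectivity to the finite irreducible Coxeter groups. We construct the labels at the prime $2$ in Section~\ref{even}, and at odd primes in Section~\ref{odd}. Theorems~\ref{main} and~\ref{two} are proved in Section~\ref{diagram}, and Corollary~\ref{ring} in Section~\ref{cohomology}. The appendix evaluates the formulae for the compact tetrahedral groups and some other examples.

\section{Reduction to the finite Coxeter groups}\label{reduction}

Chains and (co)homology have coefficients in $\F_\ell$ unless stated otherwise. We use the following standard facts \cite{Bourbaki,Davis}. Let $V_T$ be the span of the unit simple roots $\alpha_s$, $s\in T$, in the geometric representation. The set $U\subset V_S^*$ is the disjoint, locally finite union of the \emph{facets} $wF_T$, where $T$ is spherical and
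$$F_T=\{u:\alpha_s(u)=0\text{ for }s\in T,\ \alpha_s(u)>0\text{ for }s\notin T\}.$$
The union of the $F_T$ is a strict fundamental domain, and each point of $F_T$ has stabilizer $W_T$. If $W$ is finite, we identify $U$ with the Euclidean space $V_S$. The pointwise stabilizer of any subspace is then parabolic, so it is generated by reflections.

For a finite parabolic subgroup $P$, let $V_P$ be the span of its roots. As $P$ permutes its simple systems simply transitively, it has a well-defined diagram, and conjugation induces isomorphisms of diagrams. We choose a simple system and identify $N_W(P)/P$ with its stabilizer. This group acts on $P$ by diagram automorphisms, and it acts faithfully and properly on $U^P$. A subgroup generated by reflections of $U^P$ permutes its chambers simply transitively, and a closed chamber is a strict fundamental domain for it \cite[\S10.1]{Davis}.

\begin{definition}\label{labels}
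A \emph{system of labels} gives, for each connected spherical diagram $T$, a set $L(T)$, and for each $x\in L(T)$ a chain map $\sigma_x\colon Q_x\to C_*(BW_T)$ to the bar complex. Here $Q_x$ is a non-negatively graded complex whose homology is one-dimensional and lies in degree $|x|$. These data are functorial for isomorphisms of diagrams. In particular, $\Aut(T)$ acts compatibly on $L(T)$ and on $\bigoplus_xQ_x$, and $\sum_x\sigma_x$ is equivariant. We require that
\begin{enumerate}
\item $\iota_T$ fixes every label;
\item for $T\neq\mathbf F_4$, the stabilizer $\Aut(T)_x$ acts trivially on $\Ho_*(Q_x)$.
\end{enumerate}
\end{definition}

For a labelled parabolic $\pi=(P,x)$, let $Q_x$ be the tensor product of the complexes of its labels. The shuffle product is symmetric, so it gives a $G_\pi$--equivariant chain map $\sigma_x\colon Q_x\to C_*(BP)$. We denote the images of a generator of $\Ho_*(Q_x)$ by $[x]\in\Ho_*(P)$ and $[\pi]\in\Ho_*(W)$. We omit the index $\pi$ when it is clear.

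The group $G$ acts on $\Ho_*(Q_x)$ through $\sgn$. This follows from (2) and the Koszul sign rule, because $G$ acts trivially on each component $\mathbf F_4$. Indeed, the stabilizer of a set of simple roots consists of composites of the elementary elements $w_{J\cup\{s\}}w_J$ \cite{Deodhar,BrinkHowlett}. These fix the roots of a component $\mathbf F_4$, since no connected spherical diagram contains $\mathbf F_4$ properly.

Let $\Omega\subset U$ be open and $W$--invariant, and put $Z(\Omega)=Z\cap(\Omega\times\R^O)$. The projection $Z(\Omega)\to\Omega$ is equivariant for the subgroup $P\rtimes Y$ of $W$, with $P$ acting trivially on $Z(\Omega)$. Passing to Borel constructions, we obtain chain maps
$$C_*(Z(\Omega)\times EY)\otimes_YQ_x\xrightarrow{\ \sigma_x\ }C_*\big((Z(\Omega)\times EY\times BP)/Y\big)\longrightarrow C_*(\Omega\times_WEW),$$
which are natural in $\Omega$. Their sum over the conjugacy classes induces the \emph{comparison map}
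$$\Theta_\Omega\colon\bigoplus_\pi\Ho^{Y_\pi}_{*-|x|}(Z_\pi(\Omega);\sgn)\longrightarrow\Ho^W_*(\Omega).$$
Two choices of representative, simple system and chamber differ by an element of $W$, so they give isomorphic maps. The target of $\Theta_U$ is $\Ho_*(W)$. We call a spherical diagram $T$ \emph{good} if the map $\Theta_{V_T}$ for the group $W_T$ is bijective.

\begin{theorem}\label{pivotal}
\begin{enumerate}
\item If all connected spherical subsets of $S$ are good, then $\Theta_U$ is bijective.
\item If $W$ is finite and all connected proper subsets of $S$ are good, then $\Theta_{V_S\setminus0}$ is bijective.
\end{enumerate}
\end{theorem}

The proof rests on the following local statement.

\begin{lemma}\label{slice}
Let $T$ be good. Let $\Omega'\subset U$ be open, $W_T$--invariant, disjoint from its translates by the elements outside $W_T$, and $W_T$--homeomorphic to $V_T\times\R^d$ with trivial action on $\R^d$. Then $\Theta_\Omega$ is bijective for $\Omega=W\Omega'$.
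\end{lemma}

\begin{proof}
The target is $\Ho_*(W_T)$. The connected components of $\Omega^P$ are the sets $(w\Omega')^P$ with $w^{-1}Pw\subset W_T$. Send such a component to $w^{-1}\pi$. This identifies the pairs consisting of a $W$--class of $\pi$ and a $G_\pi$--orbit of components with the $W_T$--classes of labelled parabolics of $W_T$.

Fix such a pair. Some component in the orbit meets $C$. After conjugating our choices, we may assume that it is $X=(\Omega')^P$. We mark with a prime the objects attached to $\pi$ in the group $W_T$. The stabilizer of $X$ in $G$ is $G'$. A reflection whose mirror meets $X$ stabilizes $X$, so the mirrors of $R$ cut $X$ into the chambers of $R'$. The group $R'\subset R$ permutes these transitively, and $R$ acts freely on its own chambers. Hence $C\cap X$ is a single chamber, which we take to be $C'\times\R^d$. It follows that $Y\cap G'=Y'$.

Suppose that $gX$ meets $C$, and write $g=yr$ with $y\in Y$ and $r\in R$. Then $r^{-1}C$ meets $X$, so $r\in R'$ and $gX=yX$. The part of $Z(\Omega)$ over the orbit of $X$ is therefore $Y\times_{Y'}(Z'\times\R^d)$. Shapiro's lemma now identifies $\Theta_\Omega$ with the comparison map of $W_T$.
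\end{proof}

\begin{proof}[Proof of Theorem~\ref{pivotal}]
For a product of finite Coxeter groups, the labelled parabolics and the objects $G,R,C,Y,Z$ are the products of those of the factors. By the K\"unneth formula, a spherical diagram is good if its components are. The empty diagram is good.

For $T$ spherical, let $\Omega'_T=W_T\cdot\bigcup_{T'\subset T}F_{T'}$ be the open star of $F_T$. The map $u\mapsto(u|_{V_T},(\alpha_s(u))_{s\notin T})$ on $\bigcup_{T'\subset T} F_{T'}$ extends to a $W_T$--homeomorphism $\Omega'_T\cong V_T\times\R_{>0}^{S\setminus T}$. So Lemma~\ref{slice} applies to $\Omega_T=W\Omega'_T$ when $T$ is good.

We have $\Omega_T\cap\Omega_{T'}=\Omega_{T\cap T'}$. The source and the target of $\Theta$ have Mayer--Vietoris sequences, and $\Theta$ respects them because it is natural on chains. By induction on the number of sets, $\Theta$ is bijective on any union of sets $\Omega_T$ such that all subsets of each $T$ are good. The union over all spherical $T$ is $U$. For $W$ finite, the union over all $T\neq S$ is $V_S\setminus0$.
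\end{proof}

We next give a criterion for a connected spherical diagram $T$ to be good. For the rest of this section, $W=W_T$ and $V=V_T$. We call $\pi=(P,x)$ \emph{proper} if $P\neq W$. Let $I(T)$ be the image of $\Ho^W_*(V\setminus0)\to\Ho_*(W)$. Its annihilator $I(T)^\perp\subset\Ho^*(W)$ is the image of $\Ho^*_W(V,V\setminus0)$. Consider two conditions on $\pi$.

\begin{ConditionA}
The order of $Y_\pi$ is prime to $\ell$.
\end{ConditionA}

\begin{ConditionB}
There is a class $\hat x\in\Ho^{|x|}(N_\pi)$ with two properties. It restricts to zero on every subgroup which fixes a non-zero vector of $V_P$. For a labelling $y$ of $P$, we have $\langle\hat x|_P,[y]\rangle\neq0$ if and only if $y=x$.
\end{ConditionB}

Under Condition B, let $\tau_\pi\in\Ho^*(W)$ be the transfer of $\hat x$. Let $\Pi$ be the set of conjugacy classes of proper $\pi$ for which $\sgn$ is trivial on $G_\pi$.

\begin{lemma}\label{criterion}
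Assume that the connected proper subsets of $T$ are good, that all proper $\pi$ satisfy Condition A, and that those in $\Pi$ satisfy Condition B. Then the classes $[\pi]$, $\pi\in\Pi$, form a basis of $I(T)$, and the classes $\tau_\pi$ form a basis of $\Ho^*(W)/I(T)^\perp$. Moreover, $T$ is good if and only if the classes $[x]$, $x\in L(T)$, form a basis of $\Ho_*(W)/I(T)$.
\end{lemma}

\begin{proof}
For $\pi$ proper, Condition A shows that $Z=C\times\R^O$ is contractible. So the summand of $\pi$ in the source of $\Theta_V$ is a line mapping onto $\F_\ell[\pi]$ if $\pi\in\Pi$, and is zero otherwise. By Theorem~\ref{pivotal}(2) and naturality, $I(T)$ lies in the span of these classes. Conversely, $[\pi]\in I(T)$ because $P$ fixes a non-zero vector.

Let $\pi=(P,x)$ and $\pi'=(P',x')$ be in $\Pi$, with $\dim V_{P'}\leq\dim V_P$. By the double coset formula, $\tau_\pi|_{P'}$ is the sum over $g\in P'\backslash W/N_\pi$ of the transfers of the restrictions of $g\hat x$ to $P'\cap gN_\pi g^{-1}$. Suppose that $gPg^{-1}\neq P'$. Then $gV_P\not\subset V_{P'}$, so some $v\in V^{P'}$ has a non-zero orthogonal projection to $gV_P$. The group $P'\cap gN_\pi g^{-1}$ fixes this projection, and the term of $g$ vanishes. If $gPg^{-1}=P'$, the term is $(g\hat x)|_{P'}$. It is non-zero on $[x']$ precisely when $g\pi=\pi'$, which holds for at most one double coset.

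Thus the matrix $\langle\tau_\pi,[\pi']\rangle$, ordered by rank, is triangular with non-zero diagonal. This proves both claims on bases. The remaining summands of $\Theta_V$ have $P=W$. They are lines mapping onto $\F_\ell[x]$, $x\in L(T)$, which proves the last claim.
\end{proof}

\section{The labels at the prime $2$}\label{even}

In this section $\ell=2$. Denote by $e$ the top Stiefel--Whitney class of $V_T$, as a representation of $W_T\rtimes\Aut(T)$ or of any subgroup. By the Thom isomorphism, $I(T)^\perp=e\Ho^*(W_T)$.

\begin{proposition}\label{labels2}
There is a system of labels such that the following holds for every connected spherical diagram $T$.
\begin{enumerate}
\item[(a)] $T$ is good.
\item[(b)] For $x\in L(T)$, there is a multiple $x^*\in\Ho^{|x|}(W_T\rtimes\Aut(T)_x)$ of $e$ with $\langle x^*|_{W_T},[y]\rangle=\delta_{xy}$ for all $y\in L(T)$.
\item[(c)] $L(T)$ is empty for $\mathbf E_6$, for $\mathbf I_2(m)$ with $m$ odd, and for $\mathbf A_{n-1}$ with $n$ not a power of $2$. No label of $\mathbf D_4$ has a stabilizer of order $3$.
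\end{enumerate}
\end{proposition}

We construct the labels by induction on $|T|$. The following lemma supplies Condition A. It is analogous to Serre's result on centralizers of involutions \cite{Serre}.

\begin{lemma}\label{reflections}
Let $T$ be connected and spherical, and suppose that labels satisfying \emph{(c)} are given on the diagrams of smaller rank. Then for each labelled parabolic $\pi$ of $W=W_T$, the group $G_\pi$ is generated by reflections of $V^P$. In other words, $Y_\pi=1$.
\end{lemma}

\begin{proof}
We may assume that $\pi$ is proper. By induction and passage to products, the statement holds inside every proper parabolic subgroup of $W$.

\emph{The classical types.} Here $W$ consists of signed permutations. Up to signs of coordinates, $V^P$ is defined by setting some coordinates to zero, dividing the others into blocks, and equating the coordinates in each block. In type $\mathbf A$, we ignore the line fixed by $W$. By (c), each block is a singleton or has even size. Regard the singletons as carrying one common label, and let $m_y$ be the number of blocks with label $y$.

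The group $G$ acts by signed permutations of blocks with equal label, and it contains all the unsigned ones. Changing the sign of a block acts on its diagram by opposition, so it preserves the label. Hence $G=\prod\Sy_{m_y}$ in type $\mathbf A$, and $G=\prod W(\mathbf B_{m_y})$ in type $\mathbf B$. In type $\mathbf D$, the group $G$ contains the sign change of each even block and of each pair of singletons. So it is $\prod W(\mathbf B_{m_y})$, or the subgroup of index two in which the factor of the singletons has type $\mathbf D$. All of these are reflection groups.

\emph{The remaining types.} Suppose that $1\neq y\in Y$. If $y$ fixed a vector $0\neq v\in V^P$, the statement for the stabilizer $W_v$ would give $y\in R$, which is impossible. As $y$ fixes the sum of the inner unit normals of the walls of $C$, we conclude that $R=1$. Thus $G$ is a non-trivial group without reflections, and in particular $\dim V^P\geq2$. Moreover, no root of $W$ is orthogonal to $V_P$, because its reflection would lie in $G$. So $P\neq1$, and $W$ is not dihedral.

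Suppose that $-1\in W$ and that $P$ contains the element acting as $-1$ on $V_P$. Then the pointwise stabilizer of $V_P$ is non-trivial, so there is a root orthogonal to $V_P$. In view of (c), this excludes $\mathbf F_4$, $\mathbf H_3$ and $\mathbf H_4$. In $\mathbf E_7$ and $\mathbf E_8$, it forces $P$ to have a component $\mathbf A_3$ or $\mathbf D_5$.

We use Bourbaki's numbering, and the classification of parabolic subgroups in type $\mathbf E$ \cite{GeckPfeiffer}. They are determined up to conjugacy by their type, except that $\mathbf E_7$ has two classes of each of the types $\mathbf A_1^3$, $\mathbf A_3\mathbf A_1$ and $\mathbf A_5$.
\begin{itemize}
\item[$\mathbf E_8$.] The possible types are $\mathbf A_3$, $\mathbf A_3\mathbf A_1$, $\mathbf A_3\mathbf A_1^2$, $\mathbf D_5$, $\mathbf D_5\mathbf A_1$ and $\mathbf A_3^2$. The first five occur in the subdiagram $\mathbf E_7$, which is orthogonal to the highest root. The last one occurs in $\mathbf D_7$, with three zero coordinates and one block of size four. The sign change of that block is a reflection in $G$.
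\item[$\mathbf E_7$.] The possible classes are represented by $\{5,6,7\}$, $\{2,5,6,7\}$, $\{3,5,6,7\}$, $\{2,3,5,6,7\}$ and $\{2,3,4,5,6\}$. The second and third are the two classes of type $\mathbf A_3\mathbf A_1$. All five are orthogonal to the highest root.
\item[$\mathbf E_6$.] The possible types are $\mathbf A_1$, $\mathbf A_1^2$, $\mathbf A_1^3$, $\mathbf A_3$, $\mathbf A_3\mathbf A_1$ and $\mathbf D_4$. The first five occur in the subdiagram $\mathbf A_5$, which is orthogonal to the highest root. For $\mathbf D_4$, the group $N_W(P)/P\cong\Aut(\mathbf D_4)\cong\Sy_3$ acts on the plane $V^P$ as a reflection group \cite{Howlett80}. Its only non-trivial subgroup without reflections has order $3$, and this is excluded by (c).
\end{itemize}
In each case we have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{labels2}]
Assume that the labels have been constructed in ranks smaller than $|T|$. Put $W=W_T$, $V=V_T$ and $A=\Aut(T)$.

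\emph{Step 1: Condition B.} Let $(J,x)$ be a labelled diagram of smaller rank. The group $W_J\rtimes\Aut(J)_x$ is a product of wreath products $(W_{T_i}\rtimes\Aut(T_i)_{x_i})\wr\Sy_{m_i}$. Write $x_i^*=e\,y_i$. In mod $2$ cohomology, the external power $y_i^{\times m_i}$ extends to the wreath product \cite[Chapter 5]{Evens}. Multiply the product of these extensions by the top Stiefel--Whitney class of $V_J$. The resulting class restricts on $W_J$ to the external product of the classes $x_i^*$, and it vanishes on stabilizers of non-zero vectors of $V_J$.

We fix one such class for each isomorphism type of labelled diagram. It pulls back to any group of isometries of $V_P$ which preserves the roots of $P$ and the labelling. In particular, it gives a class $\hat x$ satisfying Condition B. So Lemma~\ref{criterion} applies, and $\Pi$ consists of all classes of proper labelled parabolics.

If $G_\pi\neq1$, then $C_\pi$ is a convex cone which is not a linear subspace, so $C_\pi\setminus0$ is contractible. Theorem~\ref{pivotal}(2) and the independence of the classes $[\pi]$ therefore give
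\begin{equation}\label{kernel}
\ker\big(\Ho^W_*(V\setminus0)\to\Ho_*(W)\big)\;\cong\bigoplus_{\pi\in\Pi,\ G_\pi=1}\widetilde{\Ho}_{*-|x|}(V^P\setminus0).
\end{equation}

\emph{Step 2: a permutation basis.} We claim that $\Ho^*(W)$ has a homogeneous basis $\mathcal B$ with the following properties. It is permuted by $A$, and it contains a basis $L(T)$ of $e\Ho^*(W)$. Each $b\in\mathcal B$ extends to $W\rtimes A_b$, and for $b\in L(T)$ the extension can be chosen to be a multiple of $e$.

If $-1\notin W$, then $A=\{1,\iota_T\}$ and $W\rtimes A=W\times\{\pm1\}$. So $A$ acts trivially on $\Ho^*(W)$ and every class extends. Any homogeneous basis which contains a basis of $e\Ho^*(W)$ will do.

If $-1\in W$, then $-1$ lies in every $N_\pi$, since it acts on diagrams by opposition. So $G_\pi\neq1$ for all proper $\pi$, and the kernel \eqref{kernel} is zero. By the Gysin sequence, $e$ is not a zero divisor. By Lemma~\ref{criterion}, the classes
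$$e^j\tau_\pi\qquad(j\geq0,\ \pi\in\Pi)$$
then form a basis $\mathcal B$. Let $L(T)$ consist of those with $j\geq1$. The group $A$ permutes $\mathcal B$ through its action on $\Pi$. By Step 1, the class $\hat x$ is defined on the stabilizer $\widetilde N$ of $\pi$ in $W\rtimes A$. We have $W\cap\widetilde N=N_\pi$ and $W\widetilde N=W\rtimes A_b$ for $b=e^j\tau_\pi$. So the transfer of $\hat x$ from $\widetilde N$ to $W\widetilde N$ extends $\tau_\pi$. Multiplying it by $e^j$ proves the claim.

\emph{Step 3: the chain maps.} An extension of $b$ to $W\rtimes A_b$ is a morphism from the line $\F_2b$ to $C^*(BW)$ in the derived category of $\F_2[A_b]$--modules. We induce these morphisms to $A$ and sum over the orbits in $\mathcal B$. This gives a morphism $\Ho^*(W)\to C^*(BW)$ in the derived category of $\F_2[A]$--modules, which is the identity on cohomology. The inverse of its dual is represented by an $A$--equivariant chain map
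$$\Ho_*(W)\otimes C_*(EA)\longrightarrow C_*(BW),$$
which is the identity on homology. For $x\in L(T)$, let $x^\vee$ be the corresponding element of the basis dual to $\mathcal B$. Put $Q_x=\F_2x^\vee\otimes C_*(EA)$, and let $\sigma_x$ be the restriction of the above map. The requirements of Definition~\ref{labels} hold, because $\iota_T=1$ if $-1\in W$. Property (b) holds by construction, and (a) follows from Lemma~\ref{criterion}.

\emph{Step 4: property \emph{(c)}.} In the listed types, some proper parabolic subgroup has odd index. The class $e$ vanishes on it, so $e=0$ in $\Ho^*(W)$ and there are no labels.

Now let $T=\mathbf D_4$, and suppose that triality fixes the class of a proper $\pi$. We must show that all of $A$ fixes it. Triality permutes cyclically the three classes of type $\mathbf A_1^2$, and likewise those of type $\mathbf A_3$. So $P$ is trivial, or is represented by the central node, or by the three outer nodes. In the first two cases, $A$ fixes $\pi$. In the last case, $N_W(P)/P$ is generated by the reflection in the highest root, which acts trivially on the diagram of $P$. The three labels must therefore be equal, and $A$ fixes $\pi$ again.
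\end{proof}

\section{The labels at odd primes}\label{odd}

\begin{proposition}\label{labelsodd}
For every odd prime $\ell$, there is a system of labels for which all connected spherical diagrams are good.
\end{proposition}

We first collect the ingredients for type $\mathbf A$. Consider a sequence $I=(\varepsilon_1,s_1,\dots,\varepsilon_r,s_r)$ with $\varepsilon_j\in\{0,1\}$ and $s_j\geq1$. Its degree is $d(I)=\sum_j(2s_j(\ell-1)-\varepsilon_j)$. It is \emph{admissible} if $s_{j-1}\leq\ell s_j-\varepsilon_j$ for all $j>1$. Let $I'$ be obtained by deleting $(\varepsilon_1,s_1)$. Applying Dyer--Lashof operations to the generator $[1]$ of $\Ho_0(\Sy_1)$ gives a class
$$Q^I[1]=\beta^{\varepsilon_1}Q^{s_1}\cdots\beta^{\varepsilon_r}Q^{s_r}[1]\in\Ho_{d(I)}(\Sy_{\ell^r}).$$
For a class $y$ of odd degree $d$, put $\xi y=Q^{(d+1)/2}y$, which again has odd degree. Let $\Conf_m$ be the space of ordered $m$--tuples of distinct points of $\R^2$.

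\begin{theorem}[Nakaoka, Dyer--Lashof, May; F.~Cohen]\label{known}\leavevmode
\begin{enumerate}
\item The algebra $\bigoplus_n\Ho_*(\Sy_n)$ is free graded-commutative on $[1]$ and the classes $Q^I[1]$ with $I$ admissible and $2s_1>d(I')$.
\item Let $y\in\Ho_d(\Sy_b)$ with $d$ odd. Consider the maps
$$\Ho_i^{\Sy_m}(\Conf_m;\sgn)\to\Ho_i(\Sy_m;\sgn)\xrightarrow{\ \otimes y^{\otimes m}\ }\Ho_{i+md}(\Sy_b\wr\Sy_m)\to\Ho_{i+md}(\Sy_{bm}).$$
They carry a basis of $\bigoplus_m\Ho_*^{\Sy_m}(\Conf_m;\sgn)$ bijectively to the monomials in the classes $\xi^jy$ $(j\geq0)$ and $\beta\xi^jy$ $(j\geq1)$ in which each $\xi^jy$ occurs at most once.
\end{enumerate}
\end{theorem}

Part (1) is \cite[I, Theorem 4.1]{CLM}. Part (2) is the computation of the homology of the free $E_2$--space on $S^d$ \cite[III, Theorem 3.1]{CLM}. It passes from the fundamental class of $S^d$ to $y$ because the product and the operations $Q^s$ and $\beta Q^s$ are defined on mod $\ell$ chains.

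\begin{lemma}\label{configurations}
Let $X_m\subset(\R^2)^m$ consist of the tuples in which no $\ell$ points coincide. Then $\Conf_m\subset X_m$ induces an isomorphism on $\Ho_*^{\Sy_m}(-;\sgn)$.
\end{lemma}

\begin{proof}
Stratify $X_m\setminus\Conf_m$ by the pattern of coincidences, and add the orbits of strata in order of decreasing dimension. The normal bundle of a stratum $M$ is a complex bundle, equivariant for the stabilizer $K$ of $M$. By the Thom isomorphism, the relative homology at this step is a shift of $\Ho_*^K(M;\sgn)$. The pointwise stabilizer of $M$ is normal in $K$, has order prime to $\ell$, and contains a transposition. So this homology vanishes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{labelsodd}]
In all cases, $Q_x$ will be a line spanned by a cycle.

\emph{Type $\mathbf A$.} The labels of $\mathbf A_{\ell^r-1}$ are the classes $Q^I[1]$ with $I$ admissible of length $r$ and
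\begin{equation}\label{excess}
2s_1\geq d(I')+2.
\end{equation}
The other diagrams of type $\mathbf A$ have no labels. The diagram automorphism is inner, so by averaging we can represent each label by an invariant cycle.

We compare the labels with the generators in Theorem~\ref{known}(1). Let $Q^I[1]$ be a generator of odd degree $d$. From $d(I')<2s_1$ we get $d+1\leq2\ell s_1-\varepsilon_1$, hence $(d+1)/2\leq\ell s_1-\varepsilon_1$. So its images under $\xi$ and $\beta\xi$ are again generators. Conversely, let $Q^I[1]$ be a generator which violates \eqref{excess}. Then $d(I')=2s_1-1$ is odd, and admissibility gives $2s_2>d(I'')$. So $Q^I[1]$ is the image of the generator $Q^{I'}[1]$ under $\xi$ or $\beta\xi$. Hence the generators are, without repetition,
\begin{equation}\label{generators}
[1],\quad\text{the even labels,}\quad\xi^jy\ (j\geq0)\ \text{ and }\ \beta\xi^jy\ (j\geq1)\ \text{ for the odd labels }y.
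\end{equation}

Let $\Sy_n$ act on $\R^n=V\times\R$. A labelled parabolic is a partition into blocks of sizes $\ell^r$, each with a label. We give the singletons the even label $[1]$. The conjugacy class is determined by the numbers $m_y$ of blocks with label $y$. We have $G=\prod_y\Sy_{m_y}$. The subgroup $R$ is the product of the factors with $y$ even, and $Y$ is the product of those with $y$ odd. Each block has a coordinate $u_i$ on $(\R^n)^P$, and each odd block has a further coordinate $h_i$ on $\R^O$. So $Z\times\R$ is the product of a convex set and $\prod_{y\text{ odd}}X_{m_y}$.

By Lemma~\ref{configurations}, the summand of $\pi$ is $\bigotimes_{y\text{ odd}}\Ho_*^{\Sy_{m_y}}(\Conf_{m_y};\sgn)$. On it, $\Theta$ is the product of the maps in Theorem~\ref{known}(2), multiplied by $\prod_{y\text{ even}}y^{m_y}$. Thus $\Theta$ carries a basis of its source bijectively to the monomial basis in the generators \eqref{generators}, and $\mathbf A_{n-1}$ is good.

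\emph{Types $\mathbf B_n$ $(n\geq2)$ and $\mathbf D_n$ $(n\geq4)$.} These diagrams have no labels. Put $\Omega=W\cdot\R_{>0}^n$. By Lemma~\ref{slice} for the subdiagram $\mathbf A_{n-1}$, the map $\Theta_\Omega$ is bijective. So is $\Ho_*^W(\Omega)=\Ho_*(\Sy_n)\to\Ho_*(W)$, because $\Sy_n$ is the complement of a normal $2$--subgroup. It remains to show that each inclusion $Z(\Omega)\subset Z$ induces an isomorphism on $\Ho_*^Y(-;\sgn)$.

A labelled parabolic is given by signed blocks of odd sizes, so it is conjugate into $\Sy_n$. We use the coordinates $u_i,h_i$ as above. The group $G$ consists of the signed permutations of blocks with equal label, where in type $\mathbf D$ the number of sign changes is even. Let $Z_+$ be the set of all $(u,h)$ such that
\begin{itemize}
\item all $u_i\geq0$;
\item the $u_i$ belonging to each even label are in weakly decreasing order;
\item no $\ell$ blocks with the same odd label have the same $(u_i,h_i)$.
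\end{itemize}
Let $Z_0\subset Z_+$ be given by $\min u_i=0$. Adding the same constant to all $u_i$ gives $Z_+\cong Z_0\times[0,\infty)$, equivariantly for $K=\prod_{y\text{ odd}}\Sy_{m_y}$.

In type $\mathbf B$, we have $Y=K$, $Z=Z_+$ and $Z(\Omega)=Z_0\times(0,\infty)$, which proves the claim.

In type $\mathbf D$, we have $R=\prod_{y\text{ even}}W(\mathbf D_{m_y})$ and $Y=Y_0\rtimes K$. Here $Y_0$ changes an even number of signs among the odd blocks and the last block of each even label. The quotient $Z/Y_0$ is the double of $Z_+$ along $Z_0$, so it is $Z_0\times\R$. Since the blocks have odd sizes, $\Omega^P$ is defined by $\prod u_i>0$, and $Z(\Omega)/Y_0=Z_0\times(0,\infty)$. Finally, $Y_0$ is a $2$--group on which $\sgn$ is trivial, so $\Ho_*^Y(-;\sgn)=\Ho_*^K(-/Y_0;\sgn)$. The claim follows.

\emph{The exceptional and the remaining dihedral types.} We proceed by induction on the rank. As labels of $T$ we take a homogeneous basis of $\Ho_*(W_T)/I(T)$, represented by cycles which are eigenvectors for $\Aut(T)$. This is possible because $|\Aut(T)|\leq2$. For $T\neq\mathbf F_4$, the action on homology is trivial: a diagram automorphism is inner, or agrees with an inner automorphism on the rotations of a dihedral group. So Definition~\ref{labels} is satisfied, and by Lemma~\ref{criterion} it suffices to check Conditions A and B.

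Let $\pi$ be proper, with diagram $J$. The components of $J$ have rank at least $2$, and none is $\mathbf D_4$. A subdiagram of $T$ has at most two components of rank at least $2$. So the image $\overline G$ of $G$ in $\Aut(J)$ is a $2$--group. The kernel of $G\to\overline G$ is the pointwise stabilizer of $V_P$. It is generated by reflections of $W$, hence lies in $R$. Thus $Y$ is a $2$--group, and Condition A holds.

Each component $T_i$ of $J$ is exceptional, dihedral or $\mathbf A_{\ell-1}$, because $\ell^2-1\geq8$. In each case, its labels form a basis of $\Ho_*(W_{T_i})/I(T_i)$. For $\mathbf A_{\ell-1}$, this follows from Lemma~\ref{criterion}, as its only proper labelled parabolic is trivial. Let $x^*\in\bigotimes_iI(T_i)^\perp$ be the element dual to $[x]$ in the product basis. It comes from $\Ho^*_P(V_P,V_P\setminus0)$, and it is $\overline G$--invariant if $\pi\in\Pi$. By averaging, it then comes from $\Ho^*_{P\rtimes\overline G}(V_P,V_P\setminus0)$. The image of this relative class in $\Ho^*(N_\pi)$ satisfies Condition B.
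\end{proof}

\section{The homology in terms of the Coxeter diagram}\label{diagram}

From now on, $W$ is arbitrary, and we use the labels constructed in Sections~\ref{even} and~\ref{odd}.

\begin{proof}[Proof of Theorem~\ref{main}]
The isomorphism is $\Theta_U$. It is bijective by Theorem~\ref{pivotal} and Propositions~\ref{labels2} and~\ref{labelsodd}.

The space $Z$ is open in $C\times\R^O$. It is therefore a topological manifold with boundary, and we can replace it by its interior $Z^\circ$. Divide $U^P$ into facets, and divide $\R^O$ by the hyperplanes $h_i=h_j$. Stabilizers are constant on the product facets, so $Z^\circ$ is an open union of facets of a locally finite hyperplane arrangement. It retracts equivariantly onto the dual complex $K_\pi$. This is a regular cell complex with one $i$--cell for each facet of codimension $i$ in $Z^\circ$. Its cell stabilizers have order prime to $\ell$, so the summand of $\pi$ is computed by $C_*(K_\pi)\otimes_Y\sgn$.

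Send a facet $wF_T\subset U^P$ to the pair $(T,c)$, where $c$ is the $W_T$--conjugacy class of $w^{-1}\pi$. This identifies the $G$--orbits of facets with the pairs $(T,c)$ for which $c$ lies in the $W$--class of $\pi$. There are finitely many such pairs, so the above chain complex is finite. It depends only on $(P,N_\pi,O_\pi)$. There are finitely many such triples up to conjugacy, because $N_\pi$ contains the kernel of the action of $N_W(P)$ on the diagram of $P$.

Finally, let $u\in C$. The stabilizer $Y_u$ embeds into the group $Y$ formed in the finite parabolic subgroup $W_u$. For $\ell=2$, the latter is trivial by Lemma~\ref{reflections}. For odd $\ell$, the proof of Proposition~\ref{labelsodd} shows that its order is prime to $\ell$, unless a classical component of $W_u$ contains $\ell$ blocks of size at least $\ell$. This requires a subdiagram $\mathbf A_{\ell^2-1}$. So in the stated cases, $Z=C\times\R^O$ is contractible.
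\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}]
We have just seen that $Y$ acts freely on $C$. Hence $K_\pi/Y$ is a finite classifying space for $Y$. Its cells correspond to the $G$--orbits of the facets of $U^P$ which lie on no mirror. By Lemma~\ref{reflections}, these are the pairs $(T,c)$ for which the group $G$ of $c$, formed in $W_T$, is trivial. The dimension of the cell is $|T|-\dim V_P$.

We now translate this into moves, working inside $W_T$. The $G$--orbits of open facets of $V_T^P$ correspond to the labelled subsets $(J,x)$ in the conjugacy class of $\pi$. The facet across the wall $F_{J\cup\{s\}}$ from $F_J$ is $w_{J\cup\{s\}}F_{J'}$, where $J'=\iota_{J\cup\{s\}}(J)$. On $V_{J\cup\{s\}}$ we have $w_{J\cup\{s\}}=-\iota_{J\cup\{s\}}$, and $-1$ fixes all labelled parabolics. So crossing this wall performs the move at $s$. Any two open facets are joined by a gallery, hence the $W_T$--conjugacy classes correspond to the $T$--classes. A wall lies on a mirror if and only if its stabilizer exchanges the two adjacent open facets, that is, if and only if the move fixes $(J,x)$. So $G$ is trivial precisely when the class is rigid.

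Represent a rigid pair $(T,c)$ by the facet $F_T$, with $P\subset W_T$. The faces of codimension one of its dual cell correspond to the cosets $wW_{T'}\subset W_T$ with $T'=T\setminus\{s\}$ and $w^{-1}Pw\subset W_{T'}$. The stabilizer of $\pi$ in $W_T$ is $P$, which fixes each of these cosets. They therefore correspond bijectively to the $T'$--classes contained in $c$. Thus the complex in the theorem is the sum of the cellular chain complexes of the spaces $K_\pi/Y_\pi$, shifted by $|x|$. We conclude with Theorem~\ref{main}.
\end{proof}

It remains to list the labels. Put $q_T=\sum_{x\in L(T)}t^{|x|}$. If $f$ is the Poincar\'e series of a graded vector space, let $\Sym^rf$ be that of its $r$--th graded symmetric power.

\begin{proposition}\label{list}
Let $T$ be a connected spherical diagram of rank $n$.
\begin{enumerate}
\item Let $\ell=2$, and let $\Pi$ be the set of $T$--classes of labelled subsets $(J,x)$ with $J\neq T$. If $-1\in W_T$, then $L(T)=\{1,2,3,\dots\}\times\Pi$, with $\Aut(T)$ acting on $\Pi$. The pair formed by $j$ and the class of $(J,x)$ has degree $jn+|x|$. If $-1\notin W_T$, then $\Aut(T)$ acts trivially on $L(T)$. In both cases,
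$$(1-t^n)\,q_T=\sum_{\Pi}t^{|x|+n}\;-\sum_{\text{rigid classes in }\Pi}t^{|x|+n-|J|}.$$
\item Let $\ell$ be odd. Then $\Aut(T)$ acts trivially on $L(T)$. The labels of $\mathbf A_{\ell^r-1}$ are the admissible sequences $I$ of length $r$ satisfying \eqref{excess}, with degree $d(I)$. With $f=\frac{t^3+t^4}{1-t^4}$ and $g=\frac{t^7+t^8}{1-t^8}$, the other diagrams with labels are the following.
$$\begin{array}{|c|c|c|c|c|c|c|}
\hline
T&\mathbf I_2(m)&\mathbf F_4&\mathbf H_4&\mathbf E_6&\mathbf E_8&\mathbf E_8\\ \hline
\ell&\ell\mid m&3&3,\ 5&3&3&5\\ \hline
q_T&f&f^2&\Sym^2f&\Sym^3f&\Sym^4f&\Sym^2g\\ \hline
\end{array}$$
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The labels were described in Section~\ref{even}. Put $b=\sum_\Pi t^{|x|}$, and let $\rho$ be the sum over the rigid classes. The Poincar\'e series of $\Ho^*(W_T)$ is $b+q_T$. By \eqref{kernel} and the Gysin sequence, the annihilator of $e$ has the series $t^{-n}\rho$. As $q_T$ is the series of $e\Ho^*(W_T)$, we get $q_T=t^n(b+q_T)-\rho$.

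(2) Only the exceptional and dihedral types remain. There are no labels if a proper parabolic subgroup has index prime to $\ell$, since then $I(T)=\Ho_*(W_T)$. This leaves the cases in the table. By Lemma~\ref{criterion}, we obtain $q_T$ by subtracting the contributions of the proper labelled parabolics from the Poincar\'e series of $W_T$. For $\mathbf I_2(m)$, that series is $1+f$.

For $\mathbf F_4$, for $\mathbf H_4$, and for $\mathbf E_8$ at $5$, a Sylow subgroup $(\Z/\ell)^2$ lies in a product $P_1\times P_2$ of orthogonal parabolic subgroups of type $\mathbf A_2$, $\mathbf I_2(5)$ or $\mathbf A_4$. Its two factors are its only subgroups of order $\ell$ with non-zero fixed vectors, so its normalizer permutes $P_1$ and $P_2$. By Burnside's fusion theorem, it exchanges them if and only if they are conjugate, which holds except in $\mathbf F_4$. For an Abelian Sylow subgroup, the cohomology is the ring of invariants of the normalizer \cite{Swan}. The Poincar\'e series are thus $(1+f)^2$, $1+f+\Sym^2f$ and $1+g+\Sym^2g$. The proper contributions are $1+2f$, $1+f$ and $1+g$.

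Finally, let $\ell=3$ and $T=\mathbf E_{2r}$ with $r=3,4$. Modulo its center, $W_T$ is $\mathrm O_6^-(\F_2)$, respectively $\mathrm O_8^+(\F_2)$. Each elementary Abelian $3$--subgroup preserves a decomposition into $r$ anisotropic planes, so it is conjugate into the base of $\mathrm O_2^-(\F_2)\wr\Sy_r=\Sy_3\wr\Sy_r$. These subgroups detect the cohomology, because the Sylow subgroup is $(\Z/3\wr\Z/3)\times(\Z/3)^{r-3}$ \cite[\S3]{QuillenAdams}. Hence $\Ho^*(W_T)$ embeds into $\Ho^*(\Sy_3^r)^{\Sy_r}$. Every invariant class extends to $\mathrm{GL}_{2r}(\F_2)$ \cite{QuillenGL}, so the Poincar\'e series is $\sum_{i\leq r}\Sym^if$. The terms with $i<r$ are the contributions of $\emptyset$, $\mathbf A_2$, $\mathbf A_2^2$ (whose components are exchanged inside $\mathbf A_5$) and, for $r=4$, of $\mathbf E_6$.
\end{proof}

\section{The cohomology ring modulo nilpotent elements}\label{cohomology}

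Let $\ell=2$. We use Lannes's theorem that Quillen's map is an isomorphism for every finite Coxeter group \cite[Th\'eor\`eme 6.1]{Lannes}.

\begin{proof}[Proof of Corollary~\ref{ring}]
Let $\Sigma$ be the order complex of the poset of facets of $U$. It is the subdivided Davis complex, and it is equivariantly homotopy equivalent to $U$. By Section~\ref{even}, the homology of each simplex stabilizer has as a basis the classes $[\pi]$ of its labelled parabolics. Inclusions and conjugations preserve these bases. So the row $q$ of the $E^1$--page is
$$\bigoplus_{\pi:\,|x|=q}C_*(\Sigma^P/N_\pi).$$
The space $\Sigma^P/N_\pi\simeq U^P/N_\pi=C_\pi/Y_\pi$ is a classifying space for $Y_\pi$. By Theorem~\ref{main}, the $E^2$--page and the abutment have the same finite dimension in each total degree. Hence the spectral sequence degenerates.

In particular, $E^2_{0,*}=\operatorname{colim}_T\Ho_*(W_T)$ injects into $\Ho_*(W)$. Dually, $\Ho^*(W)\to\lim_T\Ho^*(W_T)$ is surjective, and its kernel has the stated dimension. An element of $\lim_E\Ho^*(E)$ determines, by Lannes's theorem, a compatible family of classes on the groups $W_T$. This family extends to $W$. Every $E$ is conjugate into some $W_T$, so Quillen's map is surjective and has the same kernel. That kernel is nilpotent because $\Sigma$ is finite-dimensional, and the target is reduced.
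\end{proof}

\appendix
\section{Evaluation of the formulae at the prime $2$}

Write $a=q_{\mathbf A_1}=t/(1-t)$. Proposition~\ref{list} gives $q_{\mathbf I_2(2m)}=a^2$ and
$$q_{\mathbf A_3}=\frac{t^3}{(1-t^2)(1-t^3)},\qquad q_{\mathbf B_3}=\frac{t^3(1+t^2)}{(1-t)^2(1-t^3)},\qquad q_{\mathbf H_3}=\frac{t^3(1-t+t^2)}{(1-t)^2(1-t^3)}.$$
For a disconnected diagram, let $q_T$ be the product over the components.

Suppose that the spherical subsets of $S$ have at most three elements. This holds for all reflection groups in hyperbolic $3$--space. The complexes of Theorem~\ref{two} are then built from points and from three graphs.
\begin{itemize}
\item $\Gamma$ has the vertex set $S$, and an edge for each subdiagram $\mathbf I_2(m)$ with $m\geq3$ odd.
\item $\overline\Lambda$ has as vertices the unordered pairs of distinct commuting generators. Each subdiagram $\mathbf A_1\mathbf I_2(m)$ with $m$ odd gives an edge between its two such pairs.
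\item $\Lambda$ has as vertices the ordered pairs of distinct commuting generators. Each subdiagram $\mathbf A_1\mathbf I_2(m)$ with $m$ odd gives two edges, one for each order. Each subdiagram $\mathbf A_3$ gives an edge between the two orderings of its ends.
\end{itemize}
Let $\beta(-)$ denote the Poincar\'e polynomial of a graph, and let $\nu$ be the number of subdiagrams $\mathbf I_2(m)$ with $m\geq4$ even. The mod $2$ Poincar\'e series of $W$ is
$$1+a\,\beta(\Gamma)+\frac{t^2}{1-t^2}\,\beta(\overline\Lambda)+\frac{t^3}{(1-t)(1-t^2)}\,\beta(\Lambda)+\nu a^2+\sum_{T\text{ spherical},\ |T|=3}q_T.$$
The terms with $\overline\Lambda$ and $\Lambda$ come from $\mathbf A_1^2$ with equal and with distinct labels.

For the nine cocompact tetrahedral groups, numbered as in \cite{Rahm}, we obtain the following table. Square brackets denote linear or branched diagrams, parentheses denote cycles, and $h=t^2/((1-t)(1-t^2))$.
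$$\begin{array}{|c|c|l|}
\hline
\text{Name}&\text{Diagram}&\text{mod $2$ Poincar\'e series}\\ \hline
CT(18)&(4,3,4,3)&1+2a+4a^2+4q_{\mathbf B_3}\\
CT(19)&[4,3,5]&1+2a+3a^2+a^3+q_{\mathbf B_3}+q_{\mathbf H_3}\\
CT(20)&[5,3^{1,1}]&1+a+2a^2+h+a^3+q_{\mathbf A_3}+2q_{\mathbf H_3}\\
CT(21)&(5,3,5,3)&1+(1+t)a+2a^2+4q_{\mathbf H_3}\\
CT(22)&[3,5,3]&1+a+a^2+2q_{\mathbf H_3}\\
CT(23)&(5,3,3,3)&1+(1+t)a+2h+2q_{\mathbf A_3}+2q_{\mathbf H_3}\\
CT(24)&[5,3,5]&1+a+a^2+2q_{\mathbf H_3}\\
CT(25)&(4,3,3,3)&1+a+a^2+2h+2q_{\mathbf A_3}+2q_{\mathbf B_3}\\
CT(26)&(4,3,5,3)&1+a+3a^2+2q_{\mathbf B_3}+2q_{\mathbf H_3}\\ \hline
\end{array}$$

\begin{remark}
In degree $2$, Theorem~\ref{two} recovers the rank of the Schur multiplier found by Howlett \cite{Howlett88}. In degree $3$, it differs in some cases from the direct sum stated in \cite[Theorem B]{Boyd}. Take a pentagon with all five edges marked $5$. Then $\Gamma$ and $\overline\Lambda$ are $5$--cycles and $\Lambda$ is a $10$--cycle. The mod $2$ Betti numbers in degrees $1,2,3$ are therefore $1,3,4$. So the $2$--primary part of $\Ho_3(W;\Z)$ has two cyclic summands, whereas that direct sum has three. In this group, a loop of moves exchanges two commuting generators. Such an exchange produces a non-split extension already in $\Ho_3((\Z/2)^2\rtimes\Z;\Z)\cong\Z/4\oplus\Z/2$.
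\end{remark}

\begin{thebibliography}{99}
\bibitem{Akita} T. Akita, \emph{A vanishing theorem for the $p$-local homology of Coxeter groups}, Bull. Lond. Math. Soc. 48 (2016); arXiv:1406.0915.
\bibitem{Allcock} D. Allcock, \emph{Normalizers of parabolic subgroups of Coxeter groups}, Algebr. Geom. Topol. 12 (2012), 1137--1143.
\bibitem{Borcherds} R. E. Borcherds, \emph{Coxeter groups, Lorentzian lattices, and K3 surfaces}, Internat. Math. Res. Notices (1998), 1011--1031.
\bibitem{Bourbaki} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres IV--VI, Hermann, 1968.
\bibitem{Boyd} R. Boyd, \emph{The low-dimensional homology of finite-rank Coxeter groups}, Algebr. Geom. Topol. 20 (2020), 2609--2655; cited from arXiv:1811.00400.
\bibitem{Brink} B. Brink, \emph{On centralizers of reflections in Coxeter groups}, Bull. London Math. Soc. 28 (1996), 465--470.
\bibitem{BrinkHowlett} B. Brink and R. B. Howlett, \emph{Normalizers of parabolic subgroups in Coxeter groups}, Invent. Math. 136 (1999), 323--351.
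\bibitem{CLM} F. R. Cohen, T. J. Lada and J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.
\bibitem{Davis} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.
\bibitem{DCS} C. De Concini and M. Salvetti, \emph{Cohomology of Coxeter groups and Artin groups}, Math. Res. Lett. 7 (2000), 213--232.
\bibitem{Deodhar} V. V. Deodhar, \emph{On the root system of a Coxeter group}, Comm. Algebra 10 (1982), 611--630.
\bibitem{Evens} L. Evens, \emph{The cohomology of groups}, Oxford University Press, 1991.
\bibitem{GeckPfeiffer} M. Geck and G. Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}, Oxford University Press, 2000.
\bibitem{Guerra} L. Guerra, \emph{The mod 2 cohomology of the infinite families of Coxeter groups of type B and D as almost Hopf rings}, arXiv:1711.04639.
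\bibitem{Howlett80} R. B. Howlett, \emph{Normalizers of parabolic subgroups of reflection groups}, J. London Math. Soc. (2) 21 (1980), 62--80.
\bibitem{Howlett88} R. B. Howlett, \emph{On the Schur multipliers of Coxeter groups}, J. London Math. Soc. (2) 38 (1988), 263--276.
\bibitem{Lannes} J. Lannes, \emph{Sur l'application de Quillen pour la cohomologie modulo 2 de certains groupes finis}, arXiv:2501.03953.
\bibitem{Nakaoka} M. Nakaoka, \emph{Homology of the infinite symmetric group}, Ann. of Math. 73 (1961), 229--257.
\bibitem{PrideStohr} S. J. Pride and R. St\"ohr, \emph{The (co)homology of aspherical Coxeter groups}, J. London Math. Soc. (2) 42 (1990), 49--63.
\bibitem{QuillenAdams} D. Quillen, \emph{The Adams conjecture}, Topology 10 (1971), 67--80.
\bibitem{QuillenGL} D. Quillen, \emph{On the cohomology and K-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972), 552--586.
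\bibitem{Rahm} A. D. Rahm, \emph{Accessing the cohomology of discrete groups above their virtual cohomological dimension}, J. Algebra 404 (2014), 152--175; arXiv:1112.4262.
\bibitem{Rusin} D. J. Rusin, \emph{The cohomology of groups generated by involutions}, Ph.D. thesis, University of Chicago, 1984.
\bibitem{Serre} J.-P. Serre, \emph{Groupes de Coxeter finis: centralisateurs d'involutions}, in: Mathematics going forward, Lecture Notes in Math., Springer, 2023.
\bibitem{Swan} R. G. Swan, \emph{The $p$-period of a finite group}, Illinois J. Math. 4 (1960), 341--346.
\bibitem{Swenson} J. A. Swenson, \emph{The mod-2 cohomology of finite Coxeter groups}, Ph.D. thesis, University of Minnesota, 2006.
\end{thebibliography}

\end{document}
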